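# Sogge's bounds for Schrödinger operators with arbitrarily large weak-$L^{n/2}$ potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sogge's spectral cluster and quasimode estimates, and the uniform Sobolev estimates, for $-\Delta_g+V$ on a closed manifold of dimension $n\ge3$. The potential may be any $V\in L^{n/2,\infty}$ whose quadratic form is closed and semibounded on $H^1$. No smallness or repulsivity is assumed. No larger rearrangement-invariant class of potentials is possible, and the range of exponents in the cluster estimate is sharp. The main step is a Liouville theorem, which also excludes positive eigenvalues for such potentials on $\mathbb R^n$.

## 1. Introduction

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n$, let $V$ be real, and let $H=-\Delta_g+V$. Put
$$p_c=\tfrac{2(n+1)}{n-1},\qquad 2^*=\tfrac{2n}{n-2},\qquad \sigma(p)=\max\Big\{n\big(\tfrac12-\tfrac1p\big)-\tfrac12,\ \tfrac{n-1}2\big(\tfrac12-\tfrac1p\big)\Big\}.$$
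For $\lambda\ge1$, let $\chi_\lambda$ be the spectral projection of $H$ onto $[\lambda^2,(\lambda+1)^2]$. We study the cluster, quasimode and resolvent estimates
$$\|\chi_\lambda\|_{2\to p}\le C\lambda^{\sigma(p)},\tag{C}$$
$$\|u\|_p\le C\lambda^{\sigma(p)-1}\|(H-(\lambda+i)^2)u\|_2,\qquad u\in\operatorname{Dom}H,\tag{Q}$$
$$\|(H-(\lambda+i\mu)^2)^{-1}\|_{r\to p}\le C\lambda^{n(\frac1r-\frac1p)-2},\qquad 1\le\mu\le\lambda.\tag{R}$$

### Known results

For $V=0$, (C) and (Q) are due to Sogge [So], and (R) to [DKS, FS, BDK], following [KRS] on $\mathbb R^n$.

Blair, Sire and Sogge [BSS] proved (C) for $2\le p\le\infty$, and the corresponding quasimode estimates, for $V\in L^{n/2}\cap\mathcal K$. Here $\mathcal K$ is the Kato class.

The best result I know of is that of Blair, Huang, Sire and Sogge [BHSS]; see also Cuenin [Cu]. For $n\ge3$ and $V\in L^{n/2}$ they prove:

- (Q) for finite $p\geq 2$ with $\frac12-\frac1p\le\frac2n$;
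- (R) for $p,r'\ge p_c$ with $\frac1r-\frac1p=\frac2n$;
- (C) for the larger exponents, if also $V_-\in\mathcal K$.

For $n=2$ they assume $V\in\mathcal K$.

These proofs use that $V$ is a bounded function plus a small one. This fails for $V=c\,d(x,x_0)^{-2}$ with $c$ large. On $\mathbb R^n$, uniform resolvent estimates are known for $V$ in the closure of $C_c^\infty$ in $L^{n/2,\infty}$, away from an exceptional set of energies [Mi]. They are also known for critically singular potentials under repulsivity conditions [BM].

### New results

Let $n\ge3$. We norm $L^{n/2,\infty}$ by $\|V\|_*=\sup_E|E|^{\frac2n-1}\int_E|V|$. For $A,b\ge0$ and $0\le a<1$, let $\mathcal V(A,a,b)$ be the set of real $V$ such that $\|V\|_*\le A$ and
$$-\int V|w|^2\le a\|\nabla w\|_2^2+b\|w\|_2^2\qquad\text{for all }w\in H^1.\tag{1.1}$$

Since $H^1\subset L^{2^*,2}$, the form $\int|\nabla w|^2+V|w|^2$ is bounded on $H^1$. Condition (1.1), for some $a<1$ and $b$, says exactly that this form is closed and semibounded on $H^1$. The form then defines $H$. The condition is automatic for $V\ge0$, with $a=b=0$. If $V_-\in L^{n/2}$ or $V_-\in\mathcal K$, it holds with $a$ arbitrarily small. Put
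$$p_a=\frac{2^*}{1-\sqrt{1-a}}\in(2^*,\infty].$$

**Theorem 1.** *Let $n\ge3$ and $V\in\mathcal V(A,a,b)$ on $M$, with $A$ arbitrary. Then:*

1. *(C) holds for $2\le p<p_a$.*
2. *(Q) holds for $2\le p<p_a$ with $\frac12-\frac1p\le\frac2n$.*
3. *(R) holds for $p,r'\in[p_c,p_a)$ with $\frac1r-\frac1p\le\frac2n$.*

*The constants depend only on $M,g,A,a,b$ and the exponents. If also $V_-\in\mathcal K$, then (C) holds for all $2\le p\le\infty$, and so does (Q) when $n=3$, with constants depending also on $V_-$.*

This contains the estimates of [BHSS] listed above. It also covers every nonnegative $V\in L^{n/2,\infty}$. An example is $\sum_j c_j\,d(x,x_j)^{-2}$ with summable $c_j\ge0$ and a dense set of poles.

**Theorem 2 (sharpness).** *Let $n\ge3$.*

1. *Let $0\le V_0\in L^1(M)\setminus L^{n/2,\infty}(M)$. There is $V\ge0$ with $|\{V>t\}|\le|\{V_0>t\}|$ for all $t$, such that (C) fails for every $p\in[p_c,\infty]$.*
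2. *For every $0<a<1$ there are $A,b$ and $V\in\mathcal V(A,a,b)$ such that $H$ has an eigenfunction outside $L^{p_a}$.*

**Theorem 3.** *Let $n\ge3$ and $V\in\mathcal V(A,a,b)$ on $\mathbb R^n$. Then $H$ has no positive eigenvalues. For the exponents in Theorem 1(3), the bound in (R) holds for all $\lambda\ge1$ and $0<\mu\le\lambda$. If $b=0$, it holds for all $0<\mu\le\lambda<\infty$.*

In two dimensions a simpler argument removes the Kato condition on $V_+$.

**Theorem 4.** *If $n=2$, $V\in L^1(M)$ and $V_-\in\mathcal K$, then (C) and (Q) hold for $2\le p\le\infty$.*

The constants in Theorems 1 and 3 come from compactness and are not explicit. We do not consider the improvements under curvature assumptions that are also proved in [BHSS].

### Method

At any one scale, a weak-$L^{n/2}$ potential is large in only boundedly many places. If (R) failed, a blow-up at one of these places would give a nonzero, non-radiating solution of $(-\Delta+W-1)u=0$ on $\mathbb R^n$.

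The usual way to exclude such a solution ends with unique continuation. The standard unique continuation theorems in weak $L^{n/2}$ require smallness ([JK, appendix], [LW]), and strong unique continuation fails without it [W1]. Instead we blow up a second time, at a point found by varying a linear Carleman weight. The idea of varying the weight is Wolff's [W2]. The second limit solves a zero-energy equation, and conformal invariance excludes it.

## 2. Rescaling and local estimates

In Sections 2–4, $n\ge3$. Let $X_h=(M,h^{-2}g)$ for $0<h\le1$, and let $X_0=\mathbb R^n$. The Sobolev inequality $\|w\|_{2^*}\le C\|w\|_{H^1}$ and the volume bounds for balls of bounded radius are uniform in $h$.

If $V\in\mathcal V(A,a,b)$ on $M$, then $h^2H=-\Delta+W$ on $X_h$, where $W=h^2V\in\mathcal V(A,a,bh^2)$. In this section $W$ is any element of $\mathcal V(A,a,b)$ on $X_h$, and constants are uniform in $h$ and $W$.

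**Lemma 2.1.** *Let $|z|\le2$, $2\le p<p_a$, $r\ge(2^*)'$ and $\frac1r-\frac1p\le\frac2n$. If $u\in H^1_{\rm loc}$ and $(-\Delta+W-z)u=f$, then*
$$\|u\|_{L^p(B(x,1))}+\|\nabla u\|_{L^2(B(x,1))}\le C\big(\|u\|_{L^2(B(x,2))}+\|f\|_{L^r(B(x,2))}\big).$$
*Consequently, if also $r\le p$ and $2\le p_0\le p$, then*
$$\|u\|_p\le C(\|u\|_{p_0}+\|f\|_r).\tag{2.1}$$

*Proof.* This is the iteration of Moser and Brezis–Kato [BK]. Let $0\le\eta\le1$ be a Lipschitz cutoff. Testing the equation with $\eta^2\bar u$ and using (1.1) gives the gradient bound.

Let $2\le s<2/(1-\sqrt{1-a})$, so that $c_s:=4(s-1)/s^2>a$. Put $\theta=\min(|u|,L)^{s/2-1}$ and $w=|u|\theta$. Pointwise,
$$\operatorname{Re}\nabla u\cdot\nabla(\bar u\theta^2)\ge c_s|\nabla w|^2,\qquad \theta^2|u|\,|\nabla|u||\le w|\nabla w|,\qquad \eta^2|u|\theta^2\le(\eta w)^{2-2/s}.$$
Testing with $\eta^2\bar u\theta^2$ therefore gives
$$c_s\|\eta\nabla w\|_2^2+\int W(\eta w)^2\le2\int\eta w|\nabla w||\nabla\eta|+2\|\eta w\|_2^2+\|f\|_{L^{r_s}(\operatorname{supp}\eta)}\|\eta w\|_{2^*}^{2-2/s},$$
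where $\frac1{r_s}=\frac2n+\frac{n-2}{sn}$. Apply (1.1) to $\eta w$, use $c_s>a$ and the Sobolev and Young inequalities, and let $L\to\infty$. This gives
$$\|u\|_{L^{sn/(n-2)}(\{\eta=1\})}\le C\big(\|u\|_{L^s(\operatorname{supp}\eta)}+\|f\|_{L^{r_s}(\operatorname{supp}\eta)}\big).$$
Starting from $s=2$, finitely many steps reach the exponent $\max(p,2^*)$, with $r_s\le r$ at each step. Summing over balls gives (2.1). ∎

**Lemma 2.2.** *Let $z=(1+i\varepsilon)^2$ with $0<\varepsilon\le1$, and let $\mathcal R=(-\Delta+W-z)^{-1}$. Suppose that*
$$\|\mathcal R\|_{p_c'\to p_c}\le C_0.\tag{2.2}$$
*Then, for $p,r'\in[p_c,p_a)$,*
$$\|\mathcal R\|_{r\to p}\le C\ \text{ if }\tfrac1r-\tfrac1p\le\tfrac2n,\qquad \|\mathcal R\|_{2\to p}\le C\varepsilon^{-1/2}\ \text{ if }\tfrac12-\tfrac1p\le\tfrac2n.\tag{2.3}$$

*Proof.* The operator $\mathcal R:H^{-1}\to H^1$ is its own transpose. For the first bound we may therefore assume $p\ge r'$, which forces $r'\le2^*$. By (2.1), $\mathcal R$ is bounded from $L^{p_c'}$ to $L^{r'}$. By duality it is bounded from $L^r$ to $L^{p_c}$, and by (2.1) again from $L^r$ to $L^p$.

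For the second bound, note that $2\varepsilon\|\mathcal Rf\|_2^2=|\operatorname{Im}\langle f,\mathcal Rf\rangle|\le C_0\|f\|_{p_c'}^2$. Now use duality and (2.1). ∎

For $W=0$, (2.2) holds uniformly for $h\le\varepsilon\le1$. This is [FS, Theorem 1] after rescaling when $h>0$, and [KRS] when $h=0$. We call (2.3) with $W=0$ the *free estimates*.

### The potential at unit scale

Fix $p_1\in(2^*,p_a)$ so close to $2^*$ that $\frac1{p_c'}-\frac1{p_1}\le\frac2n$. Then fix $q\in(p_c,2^*)$ so close to $2^*$ that the exponents defined by
$$\tfrac1\rho=\tfrac1{q'}-\tfrac1{p_1},\qquad \tfrac1m=\tfrac1{q'}-\tfrac1q$$
satisfy $1<\rho<\frac n2<m$. Note that $\rho'<2^*$.

Let $\{x_i\}$ be a maximal $1$-separated set. Put $B_i=B(x_i,1)$, $B_i^*=B(x_i,2)$ and $\omega_i=\|W\|_{L^\rho(B_i)}$. Since $\rho<n/2$, we have $\omega_i\le C$.

If $\omega_i>\delta$, then $\|W1_{|W|>c\delta}\|_{L^\rho(B_i)}>\delta/2$ for a small fixed $c$. Also $\int_{|W|>c\delta}|W|^\rho\le C\delta^{\rho-n/2}$. Hence
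$$\#\{i:\omega_i>\delta\}\le C\delta^{-n/2},\qquad \|\omega\,1_{\omega\le\delta}\|_{\ell^m}\le C\delta^{1-\frac n{2m}},\qquad\|\omega\|_{\ell^m}\le C.\tag{2.4}$$
For $u$ and $f$ as in Lemma 2.1, that lemma with $p=p_1$ and Hölder's inequality give
$$\|Wu\|_{L^{q'}(B_i)}\le C\omega_i\big(\|u\|_{L^2(B_i^*)}+\|f\|_{L^{p_c'}(B_i^*)}\big).\tag{2.5}$$
Suppose that $f=0$ and that $\phi$ is $L$-Lipschitz on each $B_i^*$ with $i\in I$. Hölder's inequality for sums then gives
$$\|e^\phi Wu\|_{L^{q'}(\bigcup_IB_i)}\le C_L\|\omega\|_{\ell^m(I)}\|e^\phi u\|_{L^q(\bigcup_IB_i^*)}.\tag{2.6}$$
For a fixed $W$ on $\mathbb R^n$, the tail $\|\omega\|_{\ell^m(\{|x_i|\ge R\})}$ tends to $0$ as $R\to\infty$. This holds even if $W$ is not small at infinity in $L^{n/2,\infty}$.

**Lemma 2.3.** *Let $h_j\to0$, with $h_j=0$ allowed, and use normal coordinates about any point of $X_{h_j}$. Let $W_j\in\mathcal V(A,a,b_j)$ with $b_j\to b_\infty$, and let $z_j\to z$ with $|z_j|\le2$. Suppose that $u_j\in H^1_{\rm loc}$ is bounded in $L^2_{\rm loc}$ and that $(-\Delta+W_j-z_j)u_j\to0$ in $L^{p_c'}_{\rm loc}$.*

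*Then there are $W\in\mathcal V(A,a,b_\infty)$ on $\mathbb R^n$ and $u\in H^1_{\rm loc}$ with $(-\Delta+W-z)u=0$ such that, along a subsequence, $u_j\to u$ in $L^q_{\rm loc}$ and $W_ju_j\to Wu$ as distributions.*

*Proof.* The metrics converge smoothly to the Euclidean metric on compact sets. By Lemma 2.1 and Rellich's theorem, a subsequence of $u_j$ converges weakly in $H^1_{\rm loc}$ and strongly in $L^q_{\rm loc}$ and $L^{\rho'}_{\rm loc}$. We may also assume that $W_j\rightharpoonup W$ in $L^\rho_{\rm loc}$. Thus the products converge, and the equation passes to the limit.

The bound $\|W\|_*\le A$ follows from weak lower semicontinuity. Inequality (1.1) passes to the limit for $w\in C_c^\infty$, and it extends to $H^1$ by density. ∎

## 3. A Liouville theorem

**Theorem 3.1.** *Let $W\in\mathcal V(A,a,b)$ on $\mathbb R^n$, and let $u\in H^1_{\rm loc}\cap L^q$ solve $(-\Delta+W-1)u=0$. If*
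$$\int_{|x|\le R}|u|^2\le CR^{1-\gamma}\qquad(R\ge1)\tag{3.1}$$
*for some $\gamma\in(0,1]$, then $u=0$.*

### 3.1. Two Carleman estimates

The first is due to Koch and Tataru [KT, Proposition 4], in the case where their long-range potential equals $1$. Fix $\tau_1>0$, and let $\phi$ be radial with
$$r\phi'(r)=\tau_1+(\tau\sqrt r-\tau_1)\frac{\tau^2}{\tau^2+\alpha r}.$$
Let $v$ be supported in $\{|x|>1\}$, with $|x|^{\tau_1-1/2}v\in L^2$. Uniformly for large $\tau$ and small $\alpha>0$,
$$\|e^\phi v\|_{\ell^2W^{1/(n+1),\,p_c}}\le C\|e^\phi(\Delta+1)v\|_{\ell^2W^{-1/(n+1),\,p_c'}},$$
where $\ell^2$ refers to dyadic annuli. Since $W^{1/(n+1),p_c}\subset L^q$ and $q'<2<q$, this implies
$$\|e^\phi v\|_q\le C\|e^\phi(\Delta+1)v\|_{q'}.\tag{3.2}$$

The second is of Kenig–Ruiz–Sogge type. We include the proof.

**Lemma 3.2.** *Uniformly for $k$ in a compact subset of $\mathbb R^n\setminus\{0\}$ and $0\le E\le1$, if $e^{k\cdot x}v\in L^2$, then*
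$$\|e^{k\cdot x}v\|_q\le C\|e^{k\cdot x}(\Delta+E)v\|_{q'}.$$

*Proof.* Rotate so that $k=|k|e_n$, and put $\mu=(|k|^2+E)^{1/2}$. The conjugated operator has symbol $P(\xi)=|\xi|^2-\mu^2+2i|k|\xi_n$, up to sign. By duality and Cauchy–Schwarz, it suffices to prove
$$\int|P|^{-1}|\hat f|^2\le C\|f\|_{q'}^2.$$

Let $d(\xi)=||\xi'|-\mu|+|\xi_n|$. Where $d\ge\mu/2$ we have $|P|\ge c(1+|\xi|^2)$, and we use $L^{q'}\subset H^{-1}$. Elsewhere $|P|\ge cd$. We claim that, for $2\le p\le2^*$ and $\delta\le\mu/2$,
$$\int_{d\le\delta}|\hat f|^2\le C\delta^{(n+2)(\frac12-\frac1p)}\|f\|_{p'}^2.\tag{3.3}$$

For $p=2$ this is Plancherel's theorem. The exponent $p=2^*$ is the Stein–Tomas exponent in $\mathbb R^{n-1}$. For this $p$ the left side of (3.3) is therefore at most
$$C\delta\int_{|\xi_n|\le\delta}\|\mathcal F_{x_n}f(\cdot,\xi_n)\|_{L^{p'}(\mathbb R^{n-1})}^2\,d\xi_n\le C\delta^{1+2/n}\|f\|_{p'}^2,$$
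by the Hölder, Minkowski and Hausdorff–Young inequalities. Interpolation proves (3.3).

For $p=q$ the power of $\delta$ exceeds $\frac{n+2}{n+1}>1$, so we can sum over dyadic $\delta$. ∎

### 3.2. Zero energy

**Proposition 3.3.** *Let $U\in\mathcal V(A,a,0)$ on $\mathbb R^n$, and let $v\in H^1_{\rm loc}$ solve $(-\Delta+U)v=0$. If $e^{k\cdot x}v\in L^q$ for all $k$ in a nonempty open set $\Omega$, then $v=0$.*

*Proof.* Suppose that $v\ne0$, and put $S(x)=\|v\|_{L^2(B(x,1))}$.

*Step 1: the growth rate.* For a real cutoff $\eta$, the equation and (1.1) give
$$(1-a)\|\nabla(\eta v)\|_2^2\le\int|\nabla(\eta v)|^2+U|\eta v|^2=\|v\nabla\eta\|_2^2.$$
Hence $\|v\|_{L^{2^*}(|x|\le R)}\le CR^{-1}\|v\|_{L^2(R\le|x|\le2R)}$. So there are points $y_j\to\infty$ with $S(y_j)\ge|y_j|^{-n}$, and we may assume that $y_j/|y_j|\to\theta$.

Choose $k\in\Omega\setminus\mathbb R\theta$, and define $t$ by
$$-t=\limsup_{|x|\to\infty}\frac{\log S(x)+k\cdot x}{|x|}.$$
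Since $\Omega$ is open, $t>0$. The points $y_j$ show that $-t\ge k\cdot\theta>-|k|$. Thus $0<t<|k|$.

Put $\phi_0(x)=k\cdot x+t|x|$. There are $R_j\to\infty$ and unit vectors $\nu_j\to\nu$ such that
$$S(x)e^{\phi_0(x)}\le e^{o(|x|)}\ \text{ as }x\to\infty,\qquad S(R_j\nu_j)e^{\phi_0(R_j\nu_j)}=e^{o(R_j)}.\tag{3.4}$$

*Step 2: a conformal weight.* The vector $\zeta=k+t\nu$ is nonzero, and
$$\phi_0(\nu+y)=\phi_0(\nu)+\zeta\cdot y+\tfrac t2|y^\perp|^2+O(|y|^3),\qquad y^\perp=y-(y\cdot\nu)\nu.$$
Let $\beta=2(\zeta\cdot\nu)\nu-\zeta$, and consider the Möbius map
$$\kappa(y)=\frac{y+\delta|y|^2\beta}{1+2\delta\,\beta\cdot y+\delta^2|\beta|^2|y|^2}.$$
Then $\zeta\cdot\kappa(y)=\zeta\cdot y+\delta Q(y)+O(|y|^3)$, where
$$Q(y)=(\beta\cdot\zeta)|y|^2-2(\beta\cdot y)(\zeta\cdot y).$$
Since $Q(\nu)=-|\zeta|^2<0$, the form $\frac t2|y^\perp|^2-\delta Q(y)$ is positive definite for small $\delta>0$. Fix such a $\delta$, and put
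$$\kappa_R(x)=R\kappa(x/R-\nu),\qquad\psi_R=R\phi_0(\nu)+\zeta\cdot\kappa_R,\qquad D_l=B(R\nu,l\,r_0R).$$
If $r_0<1/6$ is small enough, then for some $c>0$,
$$\psi_R(x)\le\phi_0(x)-c|x-R\nu|^2/R\qquad\text{on }D_3.\tag{3.5}$$

On $D_3$ the conformal factor $J$ of $\kappa_R$ is bounded above and below, and $\psi_R$ is Lipschitz, uniformly in $R$. Recall that
$$\Delta\big(J^{\frac{n-2}2}\,w\circ\kappa_R\big)=J^{\frac{n+2}2}(\Delta w)\circ\kappa_R.$$
Lemma 3.2 with $k=\zeta$ and $E=0$ therefore gives
$$\|e^{\psi_R}w\|_q\le C\|e^{\psi_R}\Delta w\|_{q'}$$
for $w\in H^1$ supported in $D_2$, with $C$ independent of $R$.

*Step 3: the contradiction.* Take $w=\eta v$, where $\eta=1$ on $D_1$ and $\operatorname{supp}\eta\subset D_2$. By (2.6), as $R\to\infty$,
$$\|e^{\psi_R}v\|_{L^q(D_1)}\le o(1)\|e^{\psi_R}v\|_{L^q(D_3)}+C\|e^{\psi_R}(|v|+|\nabla v|)\|_{L^{q'}(D_2\setminus D_1)}.$$
By Lemma 2.1, (3.4) and (3.5), the contributions of $D_3\setminus D_1$ are at most $e^{-cr_0^2R+o(R)}$. Absorbing the contribution of $D_1$, we get
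$$\|e^{\psi_R}v\|_{L^q(D_1)}\le e^{-cr_0^2R+o(R)}.$$
For $R=R_j$ large, $D_1$ contains $B(R_j\nu_j,1)$, and $\psi_R=\phi_0+o(R)$ on this ball. This contradicts the second part of (3.4). ∎

### 3.3. Proof of Theorem 3.1

*Step 1: some decay in $L^q$.* Let $\eta$ equal $1$ on $\{R\le|x|\le2R\}$ and be supported in $\{R/2\le|x|\le4R\}$, with the usual derivative bounds. Apply the free estimates with $\varepsilon=1/R$ to $\eta u$. Using (2.6), Lemma 2.1 and (3.1), we get
$$\|\eta u\|_q\le C\|\eta Wu\|_{q'}+CR^{-1/2}\||u|+|\nabla u|\|_{L^2(|x|\le4R)}\le o(1)\|u\|_{L^q(R/4\le|x|\le8R)}+CR^{-\gamma/2}.$$
So the bounded function $T(R)=\sup_{R'\ge R}\|u\|_{L^q(R'\le|x|\le2R')}$ satisfies
$$T(R)\le o(1)T(R/4)+CR^{-\gamma/2}.$$
Hence $T(R)=O(R^{-\gamma/2})$. With $\tau_1=\gamma/4$, we now have $\langle x\rangle^{\tau_1}u\in L^q$. By (3.1), also $\langle x\rangle^{\tau_1-1/2}u\in L^2$.

*Step 2: superexponential decay.* Fix $L\ge1$ and let $R$ be large. In (3.2) take $\tau=L\sqrt R$, and normalize $\phi$ to vanish at $|x|=R$. Then $|\nabla\phi|\le\tau|x|^{-1/2}\le2L$ for $|x|\ge R/2$.

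Apply (3.2) to $\eta u$, where now $\eta=0$ for $|x|\le R$ and $\eta=1$ for $|x|\ge R+1$. By (2.6) and Lemma 2.1,
$$\|e^\phi u\|_{L^q(|x|\ge R+1)}\le C_L\|\omega\|_{\ell^m(\{|x_i|\ge R-1\})}\|e^\phi u\|_{L^q(|x|\ge R-3)}+C_LR^n.$$
The norms are finite by Step 1, because $e^\phi\le C_{\tau,\alpha}|x|^{\tau_1}$ at infinity. For $R\ge R(L)$ we absorb the first term and obtain $\|e^\phi u\|_{L^q(|x|\ge R+1)}\le C_LR^n$, uniformly in $\alpha$.

As $\alpha\to0$, $\phi$ tends to $2\tau(\sqrt{|x|}-\sqrt R)$. Therefore
$$\|u\|_{L^q(|x|\ge4R)}\le C_LR^ne^{-2LR}.$$
Since $L$ is arbitrary, $e^{k\cdot x}u\in L^2\cap L^q$ for every $k\in\mathbb R^n$.

*Step 3: blow-up.* Suppose that $u\ne0$. For $\tau\ge1$, put
$$u_\tau(x)=u(x/\tau),\qquad W_\tau(x)=\tau^{-2}W(x/\tau).$$
Then $W_\tau\in\mathcal V(A,a,b\tau^{-2})$ and $(-\Delta+W_\tau-\tau^{-2})u_\tau=0$.

Let $K$ be the closed unit ball centred at $2e_1$. Apply Lemma 3.2 to $u_\tau$ with $k\in K$, and let $\omega_i$ now refer to $W_\tau$. By (2.4) and (2.6), there is $\delta>0$, independent of $\tau$, such that the balls with $\omega_i\le\delta$ can be absorbed. The other indices form a set $I_\tau$ with at most $N$ elements, where $N$ is independent of $\tau$. By (2.5),
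$$\|e^{k\cdot x}u_\tau\|_q\le C\max_{i\in I_\tau}e^{k\cdot x_i}\|u_\tau\|_{L^2(B_i^*)}\qquad(k\in K).\tag{3.6}$$

Discard the terms on the right that vanish. At least one term remains. The logarithms of the remaining terms are affine in $k$, so the subset of $K$ on which a given term is maximal is convex. One of these subsets has volume at least $|K|/N$. Being a convex subset of a unit ball, it contains a ball $B(k_\tau,c)$ with $c=c(n,N)>0$. For the corresponding index $i$, put
$$v_\tau(x)=u_\tau(x_i+x)/\|u_\tau\|_{L^2(B_i^*)}.$$
Then $\|v_\tau\|_{L^2(B(0,2))}=1$. By (3.6), $\|e^{k\cdot x}v_\tau\|_q\le C$ for $k\in B(k_\tau,c)$.

Let $\tau\to\infty$ along a sequence with $k_\tau\to k_0$. Lemma 2.3 gives a limit $v\ne0$ that solves $(-\Delta+U)v=0$ with $U\in\mathcal V(A,a,0)$. By Fatou's lemma, $e^{k\cdot x}v\in L^q$ for all $k\in B(k_0,c)$. This contradicts Proposition 3.3. ∎

## 4. The resolvent estimate

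Let $G_\pm$ be the convolution kernels of $(-\Delta-1\mp i0)^{-1}$ on $\mathbb R^n$. The following form of Agmon's argument is in the spirit of [GS, IS].

**Lemma 4.1.** *If $F\in L^{q'}(\mathbb R^n)$ and $u=G_+*F=G_-*F$, then (3.1) holds for some $\gamma\in(0,1)$.*

*Proof.* For $r\in[\frac12,\frac32]$, let $K_r(x)=\int_{S^{n-1}}e^{irx\cdot\theta}d\theta$. By the Stein–Tomas theorem we may define
$$\Sigma(r)=\int_{S^{n-1}}|\hat F(r\theta)|^2d\theta=\langle K_r*F,F\rangle.$$
Since $G_+-G_-$ is a nonzero multiple of $K_1$, we have $\Sigma(1)=0$.

Consider convolution with a smooth dyadic piece of $K_r$ at $|x|\sim T$. As in [To], its $L^1\to L^\infty$ norm is $O(T^{-(n-1)/2})$ and its $L^2\to L^2$ norm is $O(T)$. Its $L^{q'}\to L^q$ norm is therefore $O(T^{-\gamma_0})$, where $\gamma_0=(n+1)(\frac12-\frac1q)-1>0$.

For $|x|\lesssim T$, use instead $|K_r-K_1|\le C|r-1|T$ and Young's inequality. Altogether,
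$$\Sigma(r)\le C(T^{-\gamma_0}+|r-1|T^{n+1})\qquad(T\ge1).$$
Hence $\Sigma(r)\le C|r-1|^\gamma$ with $\gamma=\gamma_0/(n+1+\gamma_0)$.

It follows that $\hat F/(|\xi|^2-1)$ is integrable near the unit sphere. It is square integrable away from the sphere, because $F\in H^{-1}$. By dominated convergence in the limit defining $G_+*F$, it equals $\hat u$.

Let $R\ge2$. The part of $u$ with frequencies $||\xi|-1|\ge1/R$ has squared $L^2$ norm at most
$$C+C\int_{1/R}^1s^{\gamma-2}ds\le CR^{1-\gamma}.$$
For the other part, use the Agmon–Hörmander bound $\|\widehat{g\,d\theta}\|_{L^2(|x|\le R)}\le CR^{1/2}\|g\|_{L^2(S^{n-1})}$. The norm of this part in $L^2(|x|\le R)$ is at most
$$CR^{1/2}\int_0^{1/R}s^{\gamma/2-1}ds\le CR^{(1-\gamma)/2}.\qquad∎$$

**Proposition 4.2.** *Estimate (2.2) holds uniformly for $0<\varepsilon\le1$, $0\le h\le\varepsilon$ and $W\in\mathcal V(A,a,b)$ on $X_h$.*

*Proof.* Otherwise there are $h_j\le\varepsilon_j$, potentials $W_j\in\mathcal V(A,a,b)$ and functions $u_j\in H^1(X_{h_j})$ such that
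$$\|u_j\|_{p_c}=1,\qquad f_j:=(-\Delta+W_j-z_j)u_j\to0\ \text{ in }L^{p_c'},\qquad z_j=(1+i\varepsilon_j)^2.$$
Taking the imaginary part of $\langle f_j,u_j\rangle$ gives
$$\varepsilon_j\|u_j\|_2^2\to0.\tag{4.1}$$

*Step 1: concentration.* Put $F_j=-W_ju_j$. The bracket in (2.5), as a sequence in $i$, is bounded in $\ell^q$ uniformly in $j$. By (2.4), $F_j$ is bounded in $L^{q'}$, and for each $\delta>0$,
$$\|F_j\|_{q'}\le C\delta^{1-\frac n{2m}}+C_\delta\Big(\sup_i\|u_j\|_{L^2(B_i^*)}+\|f_j\|_{p_c'}\Big).$$
The free estimates give $1\le C\|f_j\|_{p_c'}+C\|F_j\|_{q'}$. Taking $\delta$ small, we find points $y_j$ with $\|u_j\|_{L^2(B(y_j,2))}\ge c>0$ for large $j$.

By (4.1), $\varepsilon_j\to0$, and so $h_j\to0$. Apply Lemma 2.3 in normal coordinates at $y_j$. We obtain $W\in\mathcal V(A,a,b)$ on $\mathbb R^n$ and a nonzero solution $u\in L^{p_c}$ of $(-\Delta+W-1)u=0$. By (2.1), $u\in L^q$. Also $F_j\rightharpoonup F:=-Wu$ in $L^{q'}_{\rm loc}$, and $F\in L^{q'}$.

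*Step 2: the limit does not radiate.* Fix $\varphi\in C_c^\infty(\mathbb R^n)$ and a sign, and put $\psi=G_\pm*\varphi$. The asymptotics of Hankel functions give
$$|\psi|+|\nabla\psi|\le C\langle x\rangle^{-\frac{n-1}2},\qquad\partial_k\partial_l\psi=-\frac{x_kx_l}{|x|^2}\psi+O\big(\langle x\rangle^{-\frac{n+1}2}\big).$$
In particular, $\psi\in L^{p_c}\cap L^q$.

Let $r_0$ be half the injectivity radius of $M$. In normal coordinates on $X_h$, for $h|x|\le r_0$,
$$\Delta=g^{kl}(hx)\partial_k\partial_l+O(h)\cdot\nabla,\qquad g^{kl}(hx)-\delta^{kl}=O(h|x|).$$
By Gauss's lemma, $(g^{kl}(hx)-\delta^{kl})x_l=0$. So the leading term of $\partial_k\partial_l\psi$ drops out, and
$$(g^{kl}(hx)-\delta^{kl})\partial_k\partial_l\psi=O\big(h\langle x\rangle^{-\frac{n-1}2}\big).$$
Let $\eta\in C_c^\infty(B(0,r_0))$ equal $1$ near $0$, and put $\Psi_j=\eta(\varepsilon_jx)\psi$. Since $h_j\le\varepsilon_j$, for large $j$ we have
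$$(-\Delta-z_j)\Psi_j=\varphi+e_j,\qquad|e_j|\le C\varepsilon_j\langle x\rangle^{-\frac{n-1}2}1_{|x|\le r_0/\varepsilon_j}.$$
Thus $\|e_j\|_2\le C\varepsilon_j^{1/2}$. Integrating by parts on $X_{h_j}$ gives
$$\int u_j\varphi+\int u_je_j=\int f_j\Psi_j+\int F_j\Psi_j.$$
The second integral tends to $0$ by (4.1). The third tends to $0$ because $\psi\in L^{p_c}$. The fourth tends to $\int F\psi$, because $\psi\in L^q$ and $F_j$ is bounded in $L^{q'}$. Hence $u=G_\pm*F$ for both signs.

Lemma 4.1 and Theorem 3.1 now give $u=0$, a contradiction. ∎

## 5. Proofs of Theorems 1, 3 and 4

**Proof of Theorem 1.** Take $h=1/\lambda$ and $W=h^2V$. By Proposition 4.2, the bounds (2.3) hold. The first, with $\varepsilon=\mu/\lambda$, rescales to (R). The second, with $\varepsilon=h$, rescales to (Q) for $p\ge p_c$.

Now let $z=(1+ih)^2$, and let $N_p$ be the norm of $\chi_\lambda$ from $L^2(X_h)$ to $L^p(X_h)$. For $p\ge p_c$, (C) says that $N_p\le Ch^{1/2}$.

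If $u$ is in the range of $\chi_\lambda$, then so is $f=(h^2H-z)u$, and $\|f\|_2\le Ch\|u\|_2$. Thus (2.3) gives $N_{p_c}\le Ch^{1/2}$. Moreover, (2.1) gives $N_p\le CN_r$ whenever $2\le r\le p<p_a$ and $\frac1r-\frac1p\le\frac2n$. Iterating proves (C) for $p_c\le p<p_a$. For $2\le p<p_c$, both (C) and (Q) follow by interpolation with the trivial case $p=2$.

Suppose finally that $V_-\in\mathcal K$. Then $a$ can be taken arbitrarily small, so only $p=\infty$ remains. We have $|e^{-tH}f|\le e^{-t(-\Delta-V_-)}|f|$. Sturm's heat kernel bound ([St]; see [BSS, §6]) therefore gives
$$\|e^{-tH}\|_{r\to\infty}\le Ct^{-n/(2r)}e^{\Lambda t}$$
for some $\Lambda\ge0$. The same bound holds for $h^2H$ on $X_h$. Integrating in $t$, we see that $(h^2H+\Lambda+1)^{-1}$ maps $L^r(X_h)$ to $L^\infty$ uniformly in $h$ when $r>n/2$. Hence
$$\|u\|_\infty\le C\big(\|u\|_p+\|(h^2H-z)u\|_r\big)\qquad(p,r>n/2).\tag{5.1}$$
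This gives $N_\infty\le CN_r$ for large finite $r$. For $n=3$ we may take $r=2$, which gives (Q) with $p=\infty$. ∎

**Proof of Theorem 3.** A positive eigenvalue can be rescaled to $1$. An eigenfunction lies in $H^1\subset L^q$ and satisfies (3.1), so it vanishes by Theorem 3.1. For the resolvent bounds, apply Proposition 4.2 and Lemma 2.2 with $h=0$, $\varepsilon=\mu/\lambda$ and $W=\lambda^{-2}V(\cdot/\lambda)\in\mathcal V(A,a,b\lambda^{-2})$. ∎

**Proof of Theorem 4.** Here $H$ is defined by its form on $H^1\cap L^2(V_+\,dx)$. Work on $X_h$ with $z=(1+ih)^2$. The proof of (5.1) applies unchanged.

By [FS], which includes $n=2$, the free resolvent $\mathcal R_0$ is uniformly bounded from $L^{6/5}$ to $L^6$. As in Lemma 2.2, $\|\mathcal R_0\|_{2\to6}\le Ch^{-1/2}$. By (5.1) for $V=0$ and duality, $\|\mathcal R_0\|_{1\to6}\le C$.

Let $f=(h^2H-z)u$, so that $u=\mathcal R_0(f-h^2Vu)$. Splitting $V$ at height $N$ gives
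$$\|u\|_6\le Ch^{-1/2}\big(\|f\|_2+Nh^2\|u\|_2\big)+C\|V1_{|V|>N}\|_{L^1(M)}\|u\|_\infty.$$
Here $2h\|u\|_2\le\|f\|_2$, and $\|u\|_\infty\le C(\|u\|_6+\|f\|_2)$ by (5.1). Fixing $N$ large, we obtain $\|u\|_6+\|u\|_\infty\le Ch^{-1/2}\|f\|_2$. Rescaling and interpolating gives (Q), and (C) follows. ∎

## 6. Proof of Theorem 2

**Part 1.** We trap waves behind barriers at shrinking scales. Duyckaerts [Du] used a related idea to disprove Strichartz estimates.

Let $\mu(t)=|\{V_0>t\}|$. Choose $t_j\uparrow\infty$ with $t_j^{n/2}\mu(t_j)\to\infty$. Put $r_j=c\mu(t_j)^{1/n}$, with $c$ so small that balls of radius $2r_j$ have volume at most $\mu(t_j)/2$. After passing to a subsequence, we may assume that $\mu(t_{j+1})\le\mu(t_j)/2$ and choose disjoint balls $B(y_j,2r_j)$. Define
$$V=\sum_jt_j1_{\{r_j<d(\cdot,y_j)<2r_j\}}.$$
Then $|\{V>t\}|\le\sum_{t_j>t}\mu(t_j)/2\le\mu(t)$. In particular $V\in L^1$, and $H$ is defined as a form sum.

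Work on $X_h$ with $h=r_j$, and let $d$ be the distance from $y_j$. The potential $h^2V$ vanishes for $d<1$. On the shell $1<d<2$ it equals $K_j=t_jr_j^2$, and $K_j\to\infty$.

Let $\varphi_j$ be the normalized Dirichlet ground state of $-\Delta+h^2V$ on $\{d<2\}$, with eigenvalue $E_j$. By the min-max principle, $c\le E_j\le C$. The energy identity gives $K_j\|\varphi_j\|_{L^2(1<d<2)}^2\le E_j$. For a cutoff $\eta$ supported in the shell,
$$\|\nabla(\eta\varphi_j)\|_2^2+(K_j-E_j)\|\eta\varphi_j\|_2^2=\|\varphi_j\nabla\eta\|_2^2.$$
So $\varphi_j\to0$ in $H^1(\frac54<d<\frac74)$. Cutting off in this region and normalizing gives $u_j\in\operatorname{Dom}H$, supported in $\{d<2\}$, with
$$\|u_j\|_2=1,\qquad\|(h^2H-E_j)u_j\|_2\le\delta_j\to0.$$

At least $3/4$ of the spectral mass of $u_j$ for $h^2H$ lies within $2\delta_j$ of $E_j$. This interval is covered by $O(1+\delta_j/h)$ cluster windows with $\lambda\approx1/h$.

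If (C) held for some $p\ge p_c$, duality would give $\|\chi_\lambda u_j\|_2^2\le Ch\|u_j\|_{p'}^2\le Ch$ for each window. Then $3/4\le C(r_j+\delta_j)$, which is false for large $j$.

**Part 2.** Let $d$ be smooth and positive on $M\setminus\{x_0\}$, and equal to the distance from $x_0$ near $x_0$. Then, away from $x_0$,
$$d^\gamma\Delta d^{-\gamma}=-\gamma(n-2-\gamma)d^{-2}+O(1).$$
For $\gamma=\frac{n-2}2$, the ground state substitution gives Hardy's inequality
$$\tfrac{(n-2)^2}4\int d^{-2}|w|^2\le\|\nabla w\|_2^2+C\|w\|_2^2.$$
Now take $\gamma=\frac{n-2}2(1-\sqrt{1-a})$, so that $\gamma(n-2-\gamma)=a\frac{(n-2)^2}4$. Put $V=1+d^\gamma\Delta d^{-\gamma}$. Then $V\in\mathcal V(A,a,b)$ for some $A$ and $b$.

The function $d^{-\gamma}$ lies in $H^1$. Since points have zero capacity, it is an eigenfunction of $H$ with eigenvalue $1$. It is not in $L^{p_a}$, because $p_a=n/\gamma$. ∎
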